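\documentclass{amsart}
\usepackage{amssymb}

\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\DD{\mathbb{D}}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\curl{\operatorname{curl}}
\newcommand\dv{\operatorname{div}}
\newcommand\diag{\operatorname{diag}}
\newcommand\cA{{\mathcal A}}
\newcommand\cE{{\mathcal E}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cO{{\mathcal O}}
\newcommand\cP{{\mathcal P}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\cT{{\mathcal T}}
\newcommand\cU{{\mathcal U}}
\newcommand\cW{{\mathcal W}}
\newcommand\cZ{{\mathcal Z}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
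\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title[The ideal limit of the resistive Alfv\'en spectrum]
{The ideal limit of the resistive Alfv\'en spectrum of a tokamak}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the eigenvalues of linearized compressible resistive
magnetohydrodynamics as the resistivity tends to zero, for real analytic
axisymmetric equilibria with nested flux surfaces and a fixed toroidal mode
number. Off a discrete set of thresholds, a real frequency is a limit of
resistive eigenvalues exactly when it is an eigenfrequency of the ideal
problem. This establishes the Alfv\'en paradox in toroidal geometry. We also
show that, in an explicit complex region, the resistive eigenvalues converge
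with multiplicity to the ideal quasi-modes. The proofs use complex scaling
in the flux variable.
\end{abstract}

\maketitle

\section{Introduction}
The small oscillations of a perfectly conducting plasma at rest are governed
by a self-adjoint operator \cite{BFKK} which has continuous spectrum, even
though the plasma occupies a bounded region. Each flux surface vibrates at
frequencies of its own, and these sweep out the Alfv\'en and slow continua
\cite{Goedbloed, Pao, DG, Hameiri}. Any positive resistivity $\eta$ replaces
the continua by discrete eigenvalues, and it is an old problem to say where
these go as $\eta\to0$. Two answers are in common use in plasma physics. The
first, called the Alfv\'en paradox, is that they do not return to the
continuum. It comes from WKB analysis in slabs and cylinders
\cite{LS, DD, PaoKerner} and from computation. (Borba et al.\ \cite{Borba}
showed that the pseudospectrum does recover the continuum, which explains the
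paradox but does not locate the eigenvalues.) The second, found numerically
by Poedts and Kerner \cite{PK}, is that the weakly damped eigenvalues tend to
the ideal quasi-modes, that is, to the poles of the ideal resolvent continued
across the continuum. This is the basis of the standard method for computing
the continuum damping of Alfv\'en eigenmodes in tokamaks, and it has been
tested against ideal computations on complex contours \cite{KK, BHK}. To our
knowledge neither statement has been proved in toroidal geometry, where all
poloidal harmonics are coupled and the problem does not reduce to an ordinary
differential equation. We prove both here.

Let $\Omega\subset\RR^3$ be a solid torus of revolution, with toroidal angle
$\phi$ and closed cross-section $\Omega_0$. Let $\Psi$ be real analytic near
$\Omega_0$ and constant on $\pa\Omega_0$, and suppose that its only critical
point in $\Omega_0$ is a nondegenerate interior extremum, the magnetic axis.
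The equilibrium is
\[
B=\nabla\Psi\times\nabla\phi+\Gamma\nabla\phi,\qquad J=\curl B,\qquad
J\times B=\nabla p.
\]
Here $\Gamma$, the pressure $p>0$ and the density $\rho>0$ are real analytic
near $\Omega_0$ and constant on the level curves of $\Psi$. No assumption is
made on aspect ratio, shape, shear or ideal stability. With adiabatic index
$\gamma>0$, time dependence $e^{\lambda t}$ and an applied force $F$, the
linearized equations are
\begin{equation}\label{eq:mhd}
\begin{gathered}
\lambda\rho v=-\nabla p_1+\curl b\times B+J\times b+F,\qquad
\lambda p_1=-v\cdot\nabla p-\gamma p\dv v,\\
\lambda b=-\curl E,\qquad E+v\times B=\eta\curl b.
\end{gathered}
\end{equation}
As is customary, the equilibrium is held fixed and Ohmic heating is omitted.
The wall is perfectly conducting, so $v$ is tangent and $E$ is normal to
$\pa\Omega$. We fix $n\in\mathbb Z$ and take all perturbations proportional
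to $e^{in\phi}$.

The {\em resistive eigenvalues} are those $\lambda\notin(-\infty,0]$ for
which \eqref{eq:mhd}, with $\eta>0$ and $F=0$, has a nonzero square
integrable solution. They are isolated, and we count them with the algebraic
multiplicity recalled in \S 3. When $\eta=0$, the displacement
$\xi=v/\lambda$ satisfies $(L+\lambda^2)\xi=F/\rho$, where $L$ is the
self-adjoint ideal force operator. For $\eta\geq0$ we define the response
functions
\[
\cR_\eta(\lambda)=\int_\Omega\xi\cdot\overline{F'}\,dx,\qquad F,F'\in\cA,
\]
where $\cA$ is the dense space of fields whose covariant components are
polynomial in the poloidal coordinates $y$ of Lemma~\ref{lem:coord}.

Our first result concerns real frequencies.

\begin{thm}\label{thm:paradox}
There is a closed discrete set $\cT\subset\RR$ such that the following holds
for every $\omega\in\RR\setminus\cT$.
\begin{enumerate}
\item If $\omega^2$ is not an eigenvalue of $L$, then some fixed disc about
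$i\omega$ contains no resistive eigenvalue for any sufficiently small
$\eta>0$. Moreover,
\[
\lim_{\eta\to0+}\cR_\eta(i\omega)=\lim_{\ep\to0+}\cR_0(i\omega+\ep).
\]
\item If $\omega^2$ is an eigenvalue of $L$, isolated or embedded, then its
multiplicity $k$ is finite, and exactly $k$ resistive eigenvalues tend to
$i\omega$ as $\eta\to0$.
\end{enumerate}
\end{thm}

The thresholds $\cT$ are $0$, the continuum frequencies of the axis and the
wall, the critical values of the continuum branches, and the frequencies at
which two branches cross with slopes of opposite sign. The last assertion in
(i) shows that the power absorbed by a periodically driven plasma tends to
its ideal value, as the theory of Alfv\'en wave heating predicts \cite{KT}.

The second result reaches into the damped half-plane. In \S 3 we define a
class of admissible complex contours $z$ for the flux variable. Each comes
with a sector $\cS$, and with a set $\Sigma\subset\CC$ which is computed from
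a $4\times4$ system of ordinary differential equations on the circle.

\begin{thm}\label{thm:quasi}
Let $z$ be admissible, and let $\cG\subset\cS\setminus\Sigma$ be a connected
open set containing all large positive numbers.
\begin{enumerate}
\item The functions $\cR_0$ continue meromorphically from large $\lambda>0$
to $\cG$. The set $\cQ$ of all their poles, the quasi-modes, is discrete in
$\cG$. It consists of the eigenvalues of the ideal problem posed on $z$, and
these have finite multiplicity.
\item If $\cU\Subset\cG$ is open and $\pa\cU\cap\cQ=\emptyset$, then for all
small $\eta>0$ there are as many resistive eigenvalues in $\cU$ as
quasi-modes, both counted with multiplicity.
\item As $\eta\to0$, $\cR_\eta\to\cR_0$ locally uniformly in
$\cG\setminus\cQ$.
\end{enumerate}
\end{thm}

Complex scaling goes back to Aguilar--Combes \cite{AC} and Balslev--Combes
\cite{BC}. Mazzeo and Vasy \cite{MV} applied it transversally to the orbits
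of a compact group, working in a single symmetry type and using a separate
model for each kind of orbit. Resonances were identified with viscosity
limits by Zworski \cite{Zworski} in potential scattering, and by Galkowski
and Zworski \cite{GZ} for operators of order zero. The closest earlier
theorem is that of J\'ez\'equel and Wang \cite{JW} on the Orr--Sommerfeld
equation; see also their work \cite{JW2} on internal waves. In those problems
the dissipation is elliptic and acts on the whole unknown. Resistivity acts
on the magnetic field alone, and the role of the symbol is played here by a
differential operator along the flux surfaces. Our main task is to prove a
Fredholm estimate for this degenerate system which is uniform in $\eta$ and
holds up to the wall and the axis.

The mechanism can be seen in the equation for a shear Alfv\'en wave in a
slab,
\[
\lambda^2b+\omega_A(r)^2b-\lambda\eta\,\pa_r^2b=0,\qquad 0<r<1,
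\]
with $\omega_A$ analytic and $\omega_A,\omega_A'>0$. Replace $r$ by
$z=r+i\tau f(r)$, where $f\geq0$ vanishes near the endpoints. For $\eta>0$
this leaves the eigenvalues unchanged. On waves with radial wave number
$t/\sqrt\eta$ the new operator has symbol
$\lambda^2+\lambda t^2/z'^2+\omega_A(z)^2$, and for small $\tau$ and $t$ one
of its roots is close to
\[
i\omega_A(r)-\tau f(r)\omega_A'(r)-t^2/2 .
\]
The deformation and the resistivity thus push the root in the same direction.
If $f>0$ at the point where $\omega_A=\omega$, the symbol does not vanish for
any $r$ and $t$ when $\lambda$ is near $i\omega$, and one expects the limit
$\eta\to0$ to be regular there.

In \S 2 we write \eqref{eq:mhd} in a form which is compatible with such
deformations. In \S 3 we carry out the scaling and deduce both theorems from
a compactness property of the scaled operator, which is proved in \S 4. Some
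remaining problems are listed in \S 5.

\section{The structure of the equations}
We begin with straight field line coordinates. These are classical, but we
need them to be analytic across the axis.

\begin{lemma}\label{lem:coord}
There are positively oriented real analytic coordinates $(y,\phi)$ on
$\overline\Omega$, with $y=r(\cos\theta,\sin\theta)$ in the closed unit disc
$\DD$, in which the rotations of $\Omega$ are the translations of $\phi$, the
flux surfaces are the level sets of $r$, and
\[
dx=V(r)\,dy\,d\phi,\qquad B=a(r)\Theta+c(r)\Phi,\qquad a>0.
\]
Here $\Theta=\pa_\theta$ and $\Phi=\pa_\phi$.
\end{lemma}

\begin{proof}
The poloidal part $B_p$ of $B$ is the Hamiltonian vector field of $\pm\Psi$
for the area form $dx/d\phi$ on $\Omega_0$. By the isochore Morse lemma
\cite{Vey}, near the axis there are analytic area preserving coordinates in
which $\Psi$ is an analytic function of the squared radius. The angular
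frequency $a$ of the orbits of $B_p$ is therefore positive and analytic on
all of $\Omega_0$. Hence $\Theta=B_p/a$ generates an analytic area preserving
circle action. Average the metric of $\Omega_0$ over this action. The
geodesics issuing from the axis are then orthogonal to the orbits, so they
are the gradient lines of $\Psi$. Thus normal coordinates, suitably scaled,
identify $\Omega_0$ with $\DD$ and the action with rotation. The toroidal
component of $B$ can be written as $c+a\Theta\psi$, where $c$ is its orbit
average and $\psi$ is analytic. Replace $\phi$ by $\pm(\phi-\psi)$, with the
sign chosen to give the right orientation.
\end{proof}

Next we use the vector potential $A=-E/\lambda$, as is done in numerical
work \cite{CASTOR}. Let $H_0(\dv)$ and $H_0(\curl)$ consist of the $L^2$
fields whose extension by zero has divergence, respectively curl, in $L^2$,
and set $\cH=H_0(\dv)\times H_0(\curl)$. For $\eta>0$, the system
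\eqref{eq:mhd} with its boundary conditions says that $(\xi,A)\in\cH$ and
\begin{equation}\label{eq:weak}
\begin{split}
\int_\Omega\Big[&\,b\cdot\bar b'+(\gamma p\dv\xi+\xi\cdot\nabla p)\dv\bar\xi'
-(J\times b)\cdot\bar\xi'+\lambda^2\rho\,\xi\cdot\bar\xi'\\
&+\frac\lambda\eta(A-\xi\times B)\cdot(\bar A'-\bar\xi'\times B)\Big]dx
=\int_\Omega F\cdot\bar\xi'\,dx
\end{split}
\end{equation}
for all $(\xi',A')\in\cH$, where $b=\curl A$ and $b'=\curl A'$. Indeed,
$\xi'=0$ gives Ohm's law, and $A'=0$ then gives the momentum equation. The
ideal problem is obtained by imposing $A=\xi\times B$, $A'=\xi'\times B$ and
dropping the last term on the left.

This constraint involves $B$, which the scaling will make complex. We
therefore choose unknowns in which it involves only $\Theta$. From now on
$\nabla$, $\dv$, $\curl$, $\times$ and the bilinear dot product refer to the
{\em flat} metric $dy^2+d\phi^2$. The metric of $\RR^3$ becomes a matrix
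$g(y)$ with $\det g=V^2$. We suppress the factor $e^{in\phi}$ and regard the
unknowns as functions on $\DD$, extended by zero to $\RR^2$. Take
contravariant components for $\xi$, $B$, $J$ and covariant components for
$A$, $F$, and put
\begin{gather*}
w=V\xi,\qquad A=a\alpha+c\,w\times\Phi,\qquad u=(w,\alpha),\\
d=\dv w,\qquad\beta=\curl\alpha,\qquad e=h^{-1}(\alpha-w\times\Theta),
\qquad h=\sqrt\eta.
\end{gather*}
Invariantly, $w$ is a $2$-form and $\alpha$ is a $1$-form. Since
$\curl(w\times\Phi)=inw-d\,\Phi$, this change of unknowns is an automorphism
of $\cH$. We have $A-w\times B=ahe$, and $b=\curl A$ and $\beta$ satisfy
\begin{align}
b&=a\beta+c(inw-d\,\Phi)+\nabla a\times\alpha-(w\cdot\nabla c)\Phi,
\label{eq:b}\\
\beta&=\cL w-d\,\Theta+h\curl e\label{eq:beta}
\end{align}
as distributions on $\RR^2$. Here $\cL$ is the Lie derivative along $\Theta$.
It acts as $\pa_\theta$ on components in the polar frame $\nu=y/r$,
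$\Theta/r$, $\Phi$. We label these components by $r,\theta,\phi$, and call a
vector tangential if its $r$ component vanishes. Both $B$ and $J$ are
tangential, the latter because $\Gamma$ is a flux function.

Up to a factor $2\pi$, which we ignore throughout, the left side of
\eqref{eq:weak} is
\begin{equation}\label{eq:form}
\begin{split}
\langle P_\eta(\lambda)u,u'\rangle=\int_\DD\big[&\,V^{-1}gb\cdot b'^\dagger
+\varpi\bar d'-(J\times b)\cdot\bar w'\\
&+\lambda^2\rho V^{-1}gw\cdot\bar w'+\lambda a^2Vg^{-1}e\cdot\bar e'\,\big]dy,
\end{split}
\end{equation}
where $\varpi=V^{-1}(\gamma p\,d+w\cdot\nabla p)$ and
\[
b'^\dagger=a\bar\beta'-c(in\bar w'+\bar d'\Phi)+\nabla a\times\bar\alpha'
-(\bar w'\cdot\nabla c)\Phi .
\]
Note that no coefficient has been conjugated. For $0<\eta\leq1$ let
$\cH_\eta$ be $\cH$ with the norm
\[
\|u\|_\eta=\|U\|_{L^2},\qquad U=(w,\alpha,\beta,d,e).
\]
Let $\cH_0\subset\cH$ be the closed subspace $\alpha=w\times\Theta$, with the
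same norm and with $e=0$. Then \eqref{eq:form} defines operators
$P_\eta(\lambda)$ from $\cH_\eta$ to its antidual $\cH_\eta^*$. They are
quadratic in $\lambda$, with coefficients bounded uniformly for
$0\leq\eta\leq1$.

We shall also need de Rham's regularization \cite{deRham}, arranged so as to
preserve supports. Fix an even, radial, nonnegative $\varrho\in C_c^\infty(\DD)$
of integral $1$, and for $|x|\leq1$, $0\leq s\leq1$ consider the maps
\[
\Lambda_{x,s}(y,\phi)=((1+2\ep s)y+\ep sx,\phi).
\]
Pull-back by these maps preserves support in $\DD$. Put
$S_\ep=\int\Lambda_{x,1}^*\,\varrho(x)\,dx$. Cartan's homotopy formula in $s$
gives an operator $T_\ep$, which lowers degree by one and preserves support
in $\DD$, such that on forms supported in $\DD$
\begin{equation}\label{eq:homotopy}
1-S_\ep={\rm d}T_\ep+T_\ep{\rm d},\qquad\|T_\ep\|_{L^2\to L^2}\leq C\ep.
\end{equation}
On the components of such a form of any degree, $S_\ep=s_\ep+O(\ep)$ in
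$L^2$ operator norm, where
\[
s_\ep U(y)=\int U((1+2\ep)y+\ep x)\varrho(x)\,dx.
\]
Likewise $[s_\ep,\psi]=O(\ep)$ for smooth $\psi$.

The operator $S_\ep$ commutes with ${\rm d}$ and $\cL$, tends strongly to
$1$, and produces smooth forms supported in the open disc. By \eqref{eq:beta},
smooth compactly supported displacements are therefore dense in $\cH_0$. On
such displacements the form of $P_0(0)$ is the potential energy of
\cite{BFKK}, which is Hermitian because $J\times B=\nabla p$. It is closed
and bounded below by Lemma~\ref{lem:coercive}. The force operator $L$ is the
associated self-adjoint operator on $L^2(\rho\,dx)$.

\section{Complex scaling}
The polar components of all the coefficients extend holomorphically in $r$ to
a complex neighbourhood $\cO$ of $[0,1]$. Let $G$ be the tangential
$2\times2$ block of $g$. We choose $\cO$ so that $a$, $p$, $\rho$, $V$ and
$\det G$ do not vanish there.

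Suppose first that $z$ is a diffeomorphism of $[0,1]$ which is the identity
near the endpoints, and let $Z(y,\phi)=(z(r)\nu,\phi)$. In the polar frame
$DZ=\diag(z',z/r,1)$. Pulling back the equilibrium by $Z$ replaces
$a,c,p,\rho$ by their values at $z(r)$, and $V,g,J$ by
\[
V(z)zz'/r,\qquad DZ\,g(z,\theta)\,DZ,\qquad DZ^{-1}J(z,\theta).
\]
These formulas still make sense when $z$ is a complex $C^1$ function with
values in $\cO$, provided $z'$ and $z/r$ do not vanish. Substituting them in
\eqref{eq:b} and \eqref{eq:form} defines operators $P^z_\eta(\lambda)$, which
act on the fixed spaces $\cH_\eta$ and depend holomorphically on $z$. The
scaled coefficients satisfy $\det g=V^2$, and the scaled $J$ is tangential.

A real radial diffeomorphism $\varkappa$ preserves $\Theta$ and $\Phi$, so
pull-back of forms by it is an automorphism of each $\cH_\eta$, including
$\cH_0$. Changing variables in \eqref{eq:form} gives
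\begin{equation}\label{eq:covariance}
\langle P_\eta^{z\circ\varkappa}(\lambda)\varkappa^*u,\varkappa^*u'\rangle
=\langle P_\eta^z(\lambda)u,u'\rangle .
\end{equation}

The size of the deformation is limited by three pointwise conditions. Using
the scaled coefficients, set
\begin{gather*}
\cW(\beta,d)=V^{-1}\big[g(a\beta-cd\,\Phi)\cdot(a\bar\beta-c\bar d\,\Phi)
+\gamma p|d|^2\big],\\
\cM(w)=\rho V^{-1}gw\cdot\bar w,\qquad \cE(e)=a^2Vg^{-1}e\cdot\bar e.
\end{gather*}
These forms on $\CC^4$, $\CC^3$, $\CC^3$ are positive definite when $z=r$.

\begin{Def}
A contour $z=r+if(r)$, $f\in C_c^\infty((0,1);\RR)$, is {\em admissible} if
there is $\vartheta\in[0,\pi/2)$ with the following property. Each contour
$z_s=r+isf$, $0\leq s\leq1$, lies in $\cO$, and at every point of $\DD$ its
forms $\cW,\cM,\cE$ map nonzero vectors to
$\{\zeta\neq0:|\arg\zeta|\leq\vartheta\}$. We then put
\[
\cS=\{\lambda\neq0:\ |\arg\lambda|<\pi-2\vartheta\}.
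\]
\end{Def}

If $f$ is small in $C^1$, then $z$ is admissible with small $\vartheta$. The
sector is chosen so that for $\lambda\in\cS$ each of the two forms
\begin{equation}\label{eq:two}
\cW(\beta,d)+\lambda\cE(e),\qquad\lambda^2\cM(w)+\lambda\cE(e)
\end{equation}
has positive definite real part after multiplication by a constant, namely
$\lambda^{-1/2}$ for the first and $\lambda^{-3/2}$ for the second.

\begin{lemma}\label{lem:coercive}
If $z$ is admissible and $\lambda>0$ is large, then
$\re\langle P^{z_s}_\eta(\lambda)u,u\rangle\geq C^{-1}\|u\|_\eta^2$ for all
$s,\eta\in[0,1]$. In particular $P_\eta^{z_s}(\lambda)$ is invertible.
\end{lemma}

\begin{proof}
The form differs from $\int(\cW+\lambda^2\cM+\lambda\cE)$ by at most
\[
C(\|w\|+\|\alpha\|)(\|w\|+\|\alpha\|+\|\beta\|+\|d\|),
\]
with $C$ independent of $\lambda$. Since $\|\alpha\|\leq\|w\|+\|e\|$, this is
absorbed for large $\lambda$.
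\end{proof}

We now define the model operators. With the unscaled coefficients, write
\[
B=(ar,c)^t,\qquad N=G^{-1}+(\gamma p)^{-1}BB^t,\qquad
g^{rr}=\nu\cdot g^{-1}\nu,\qquad X=a\pa_\theta+inc.
\]
For $2\pi$-periodic $\CC^2$-valued functions $v,\mu$ of $\theta$, let
\begin{equation}\label{eq:model}
\cP(r,\kappa,\lambda)\begin{pmatrix}v\\ \mu\end{pmatrix}
=\begin{pmatrix}\lambda\rho Gv-X\mu\\
(\lambda N+\kappa g^{rr}G^{-1})\mu-Xv\end{pmatrix}.
\end{equation}
This is an elliptic system of index zero on the circle, holomorphic in
$r\in\cO$; the point $r=0$ is included. For $\kappa=0$ it is the continuum
equation of \cite{Goedbloed, Pao} in first order form. The set in
Theorem~\ref{thm:quasi} is
\[
\Sigma=\{\lambda:\ \cP(z(r),t^2z'(r)^{-2},\lambda)\text{ is not injective
for some }r\in[0,1],\ t\geq0\}.
\]

The analytic input we need is Proposition~\ref{prop:key} of the next section.
It concerns sequences $u_j\in\cH_{\eta_j}$ such that, for an admissible $z$
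and some $\lambda\in\cS$,
\begin{equation}\label{eq:singular}
\|u_j\|_{\eta_j}\leq C,\qquad u_j\rightharpoonup0\text{ in }\cH,\qquad
\|P^z_{\eta_j}(\lambda)u_j\|_{\cH^*_{\eta_j}}\to0.
\end{equation}
It states that $\|u_j\|_{\eta_j}\to0$ in each of the two cases
\begin{equation}\label{eq:cases}
\text{(a)}\ \ \eta_j=\eta>0\text{ is fixed},\qquad
\text{(b)}\ \ 0\leq\eta_j\to0\text{ and }\lambda\notin\Sigma.
\end{equation}
We assume this for the remainder of the section.

Case (a) says that $P^z_\eta(\lambda)$, $\eta>0$, has finite dimensional
kernel and closed range for $\lambda\in\cS$. Case (b), with $\eta_j=0$, says
the same of $P_0^z(\lambda)$ for $\lambda\in\cG$. The index of a
semi-Fredholm family is locally constant, so by Lemma~\ref{lem:coercive} these
families are Fredholm of index zero, and their inverses are meromorphic in
$\cS$ and $\cG$ respectively. We call the poles eigenvalues.

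Given a point $\lambda_1$ and such a family $P$, choose a finite rank
operator $K=K_1K_2$, factored through some $\CC^k$, for which
$P(\lambda_1)+K$ is invertible. Near $\lambda_1$ set
\begin{equation}\label{eq:det}
Q=(P+K)^{-1},\qquad\Delta=\det(1-K_2QK_1).
\end{equation}
The eigenvalues near $\lambda_1$ are the zeros of $\Delta$, and elsewhere
\begin{equation}\label{eq:inverse}
P^{-1}=Q+QK_1(1-K_2QK_1)^{-1}K_2Q.
\end{equation}
The multiplicity of an eigenvalue is the order of the zero of $\Delta$. It
does not depend on $K$, and at a simple pole of $P^{-1}$ it equals the rank
of the residue \cite{GS}. For $z=r$ and $\eta>0$ this defines the
multiplicity of a resistive eigenvalue.

For $F\in\cA$ let $F^z$ be the holomorphic pull-back of the $1$-form $F$ by
$Z$, regarded as the functional $u'\mapsto\int F^z\cdot\bar w'\,dy$. Put
\[
\cR^z_\eta(\lambda)=\int_\DD(\overline{F'})^z\cdot w\,dy,\qquad
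(w,\alpha)=P_\eta^z(\lambda)^{-1}F^z,
\]
where $\overline{F'}$ is the polynomial with conjugated coefficients.

\begin{lemma}\label{lem:indep}
Let $z$ be admissible. For $\eta>0$, the eigenvalues of $P^z_\eta$ in $\cS$
are the resistive eigenvalues in $\cS$, with the same multiplicities, and
$\cR_\eta^z=\cR_\eta$ in $\cS$. Also $\cR_0^z(\lambda)=\cR_0(\lambda)$ for
large $\lambda>0$.
\end{lemma}

\begin{proof}
Fix a compact interval in $(0,1)$ containing the support of $f$, and let
$\cZ$ be the affine Banach space of complex $C^1$ functions equal to $r$
outside it. Suppose $\pi$ is holomorphic near $z_s$ in $\cZ$ and is unchanged
by small real reparametrizations of $z_s$. Differentiating
$\pi(z_s\circ({\rm id}+t\psi))$ at $t=0$ shows that the differential of $\pi$
annihilates $z_s'\psi$ for all real smooth $\psi$ supported in the interval.
By complex linearity the same holds for complex $\psi$. Taking
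$\psi=if/z_s'$ gives $\frac{d}{ds}\pi(z_s)=0$.

By \eqref{eq:covariance} and Lemma~\ref{lem:coercive}, this applies to
$\pi=\cR_\eta^z(\lambda)$ for large $\lambda>0$ and any $\eta\in[0,1]$. The
claims about $\cR_\eta^z$ follow, by analytic continuation when $\eta>0$.

Now fix $\eta>0$, $s_1\in[0,1]$ and $\lambda_1\in\cS$. Take a small closed
disc about $\lambda_1$ containing no other eigenvalue of $P_\eta^{z_{s_1}}$.
For contours near $z_{s_1}$, let $\pi_l$ be the sum of
$(\lambda-\lambda_1)^l$ over the eigenvalues in the disc, with multiplicity.
It is a contour integral of $(\lambda-\lambda_1)^l\pa_\lambda\Delta/\Delta$,
hence holomorphic, and it is invariant by \eqref{eq:covariance}. So for $s$
near $s_1$ the number $\pi_0(z_s)$ is constant and $\pi_l(z_s)=0$ for
$l\geq1$. The multiplicity of $\lambda_1$ is thus locally constant in $s$,
and therefore constant on $[0,1]$.
\end{proof}

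\begin{lemma}\label{lem:dense}
The fields $F^z$, $F\in\cA$, are dense in $L^2(\DD)$ and in $\cH_0^*$.
\end{lemma}

\begin{proof}
Polynomials in $z(r)\nu$ include the functions $z^{|m|+2l}e^{im\theta}$,
$m\in\mathbb Z$, $l\geq0$. Since $\re z=r$, the curve $z^2$ is a Jordan arc.
By Walsh's theorem, every continuous function on a Jordan arc is a uniform
limit of polynomials. Hence these functions span a dense subspace of
$L^2(\DD)$. As $DZ$ is boundedly invertible, the first claim follows. The
second holds because an element of $\cH_0$ is determined by $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
By Lemma~\ref{lem:indep}, $\cR_0^z$ is a meromorphic continuation of $\cR_0$
to $\cG$. By Lemma~\ref{lem:dense}, a Laurent coefficient of $(P_0^z)^{-1}$
vanishes if the corresponding coefficient of every $\cR_0^z$ does. This
proves (i).

Fix $\lambda_1\in\cG$, and choose a finite rank $K:\cH\to\cH^*$ whose
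restriction makes $P_0^z(\lambda_1)+K$ invertible on $\cH_0$. We claim that
\begin{equation}\label{eq:uniform}
\|u\|_\eta\leq C\|(P_\eta^z(\lambda)+K)u\|_{\cH_\eta^*}
\end{equation}
for all $\lambda$ near $\lambda_1$ and all small $\eta\geq0$. If not, there
are $\lambda_j\to\lambda_1$, $\eta_j\to0$ and $u_j$ of norm $1$ for which the
right side tends to zero. We may replace $\lambda_j$ by $\lambda_1$ and assume
that $u_j\rightharpoonup u$ in $\cH$. Then $u\in\cH_0$, because
$\|\alpha_j-w_j\times\Theta\|\leq\sqrt{\eta_j}$. Testing against
$u'\in\cH_0$, for which $e'=0$, gives $(P_0^z(\lambda_1)+K)u=0$. So $u=0$
and $Ku_j\to0$. Now $u_j$ satisfies \eqref{eq:singular}, and case (b) of
\eqref{eq:cases} gives a contradiction.

Since the index is zero, \eqref{eq:uniform} shows that
$Q_\eta=(P^z_\eta+K)^{-1}$ exists and is uniformly bounded. The same passage
to weak limits shows that $Q_\eta(\lambda)\ell\rightharpoonup
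Q_0(\lambda)\ell$ in $\cH$ for each $\ell\in\cH^*$. By Vitali's theorem, the
matrix elements of $Q_\eta$ converge uniformly near $\lambda_1$, and so do
the determinants \eqref{eq:det}. Now (ii) follows from Hurwitz's theorem and
(iii) from \eqref{eq:inverse}, in both cases together with
Lemma~\ref{lem:indep}.
\end{proof}

To deduce Theorem~\ref{thm:paradox} we must find a contour for which
$i\omega\in\cG$. Write
\[
a^{-1}\cP=\lambda\mathsf C+\kappa\mathsf D-\sigma(\pa_\theta+inq),
\qquad q=c/a,\qquad\sigma(v,\mu)=(\mu,v),
\]
where $\mathsf C=a^{-1}\diag(\rho G,N)$ and
$\mathsf D=a^{-1}\diag(0,g^{rr}G^{-1})$. For real $r$ and $\omega$ we have
$\mathsf C>0$ and $a^{-1}\cP(r,0,i\omega)=iH(r,\omega)$, where
\[
H(r,\omega)=\omega\mathsf C+i\sigma\pa_\theta-nq\sigma
\]
is self-adjoint on $L^2$ of the circle. The operators
$-\mathsf C^{-1/2}H(r,0)\mathsf C^{-1/2}$ form a self-adjoint analytic family
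with fixed domain $H^1$ and compact resolvent. By
\cite[Theorem VII.3.9]{Kato}, such a family has a complete orthonormal system
of eigenfunctions which, with their eigenvalues, are analytic on $[0,1]$.
Thus there are analytic $\omega_l(r)$ and $Y_l(r)$ with
\[
H(r,\omega_l(r))Y_l(r)=0,\qquad\langle\mathsf CY_l,Y_{l'}\rangle=\delta_{ll'}.
\]
The $\omega_l$ are the continuum branches. Differentiating in $r$ gives
\begin{equation}\label{eq:FH}
\langle(\pa_rH)(r,\omega)Y_l,Y_{l'}\rangle=-\omega_l'(r)\delta_{ll'}
\qquad\text{if }\omega_l(r)=\omega_{l'}(r)=\omega.
\end{equation}
In particular $|\omega_l'|\leq C(1+|\omega_l|)$, so only finitely many
branches meet a given bounded set.

Let $\cT$ consist of $0$, the numbers $\omega_l(0)$ and $\omega_l(1)$, the
critical values of the $\omega_l$, and the values
$\omega_l(r)=\omega_{l'}(r)$ at which $\omega_l'(r)\omega_{l'}'(r)<0$. By
analyticity $\cT$ is closed and discrete. If $\omega\notin\cT$, there are
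finitely many radii at which some branch equals $\omega$. They lie in
$(0,1)$, and at each of them these branches have nonzero slopes of one sign.
We can therefore choose $f\in C_c^\infty((0,1);\RR)$ such that
\begin{equation}\label{eq:f}
f(r)\omega_l'(r)>1\qquad\text{whenever }\omega_l(r)=\omega.
\end{equation}

\begin{lemma}\label{lem:contour}
Let $\omega\notin\cT$, let $f$ satisfy \eqref{eq:f}, and let $z=r+i\tau f$.
There are $C_1,\delta>0$ such that for all small $\tau>0$ the set $\Sigma$ is
disjoint from
\[
\cG=\{\re\lambda>C_1\tau(1+|\lambda|)\}\cup
\{|\lambda-i\omega|<\delta,\ \re\lambda>-\tau\}.
\]
\end{lemma}

\begin{proof}
Suppose that $\cP(z(r),\kappa,\lambda)Y=0$, where $\kappa=t^2z'(r)^{-2}$ and
$Y=(v,\mu)$ has $L^2$ norm $1$. Since $\kappa=|\kappa|(1+O(\tau))$, we have
$\re\,\kappa\langle\mathsf D(z)Y,Y\rangle\geq c_0|\kappa|\|\mu\|^2$ with
$c_0>0$. Divide the equation by $a$, pair it with $Y$, expand $\mathsf C(z)$
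and $q(z)$ in $\tau$, and take real parts. The result is
\begin{equation}\label{eq:real}
\re\lambda\,\langle\mathsf CY,Y\rangle+c_0|\kappa|\|\mu\|^2
-\tau f\langle(\pa_rH)(r,\im\lambda)Y,Y\rangle\leq C\tau^2(1+|\lambda|).
\end{equation}
This gives $\re\lambda\leq C_1\tau(1+|\lambda|)$.

If no $\delta$ works, there are such solutions with $\tau_j\to0$,
$\lambda_j\to i\omega$, $\re\lambda_j>-\tau_j$ and $r_j\to r_*$. By
\eqref{eq:real}, $|\kappa_j|\|\mu_j\|^2\to0$. The second row of
\eqref{eq:model} gives $\|v_j\|_{H^1}\leq C(1+|\kappa_j|\|\mu_j\|)$. Pairing
the first row with $v_j$ and using $\omega\neq0$, we obtain
\[
\|v_j\|^2\leq C\|\mu_j\|\|v_j\|_{H^1}\leq C(\|\mu_j\|+|\kappa_j|\|\mu_j\|^2).
\]
Hence $\|\mu_j\|$ is bounded below, and $\kappa_j\to0$. So $Y_j$ is bounded
in $H^1$, and a subsequence converges in $L^2$ to some $Y\neq0$ with
$H(r_*,\omega)Y=0$. Write $Y=\sum x_lY_l(r_*)$, summed over the branches with
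$\omega_l(r_*)=\omega$. Dividing \eqref{eq:real} by $\tau_j$ and using
\eqref{eq:FH}, we find $\sum(f(r_*)\omega_l'(r_*)-1)|x_l|^2\leq0$. This
contradicts \eqref{eq:f}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:paradox}]
Take $\delta<|\omega|/2$ and $\tau$ small in Lemma~\ref{lem:contour}. Then
$z$ is admissible and $\cG\subset\cS$. The two pieces of $\cG$ are convex and
both contain $i\omega+\delta/2$. So Theorem~\ref{thm:quasi} applies, and at
$\lambda=i\omega+\ep$, for small $\ep>0$, the continued $\cR_0$ is the matrix
element of $(L+\lambda^2)^{-1}\rho^{-1}$. By the spectral theorem,
$\ep(L+(i\omega+\ep)^2)^{-1}$ tends weakly to $(2i\omega)^{-1}$ times the
orthogonal projection onto $\ker(L-\omega^2)$. Apply Lemma~\ref{lem:dense} to
$z$ and to the real contour. It shows that $(P_0^z)^{-1}$ has at most a
simple pole at $i\omega$, with residue of rank $\dim\ker(L-\omega^2)$. This
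number is therefore finite, and is the multiplicity of $i\omega$ in $\cQ$.
Both assertions now follow from parts (ii) and (iii) of
Theorem~\ref{thm:quasi}.
\end{proof}

\section{Analysis of the scaled operator}
In this section $z$ is a fixed admissible contour, $\lambda\in\cS$, and all
coefficients are the scaled ones. What remains to be proved is the following.

\begin{prop}\label{prop:key}
If $u_j$ satisfies \eqref{eq:singular}, then $\|u_j\|_{\eta_j}\to0$ in each
of the cases \eqref{eq:cases}.
\end{prop}

We usually omit the index $j$. A {\em test sequence} is a sequence $u_j'$
with $\|u_j'\|_{\eta_j}$ bounded. The last condition in \eqref{eq:singular}
says that \eqref{eq:form} tends to zero for every test sequence.

We first show that $u_j$ cannot oscillate on scales finer than the resistive
length $h=\sqrt\eta$. This is not immediate, since the velocity is not
dissipated. The proof uses the second of the forms \eqref{eq:two}. Write
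$D=-i\nabla_y$.

\begin{lemma}\label{lem:tight}
If $u_j$ satisfies \eqref{eq:singular} and $0<\eta_j\leq1$, then
\[
\lim_{R\to\infty}\limsup_{j\to\infty}\|1_{\{h_j|D|>R\}}U_j\|_{L^2(\RR^2)}=0.
\]
\end{lemma}

\begin{proof}
It suffices to show that every subsequence has a further subsequence with
this property. Define measures on $[0,\infty)$ by
$\mathfrak m_j([0,R])=\|1_{\{h|D|\leq R\}}U\|^2$, and assume that they
converge vaguely to $\mathfrak m$. Choose $R_j\to\infty$ so slowly that
$\mathfrak m_j([0,R_j^3])$ tends to the total mass of $\mathfrak m$. Then so
does $\mathfrak m_j([0,R_j])$, and hence
\[
U=U^{\rm lo}+U^{\rm hi}+o(1),\qquad U^{\rm lo}=1_{\{h|D|\leq R_j\}}U,\qquad
U^{\rm hi}=1_{\{h|D|>R_j^3\}}U.
\]
We must show that $U^{\rm hi}\to0$. Since
$\|U^{\rm hi}\|^2=\langle U,U^{\rm hi}\rangle$, it is enough to do so in
$L^2(\DD)$.

Put $\ep=h/R_j^2$, and denote the action of $1-s_\ep$ by a superscript
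$\sharp$. On bounded sets $s_\ep U^{\rm lo}-U^{\rm lo}\to0$ and
$s_\ep U^{\rm hi}\to0$ in $L^2$, so there $U^\sharp=U^{\rm hi}+o(1)$. For a
matrix $\psi\in C_c^\infty(\RR^2)$,
\[
|\langle\psi U^{\rm lo},U^{\rm hi}\rangle|\leq
\|\psi U^{\rm lo}\|_{H^1}\|U^{\rm hi}\|_{H^{-1}}\leq CR_j^{-2}.
\]
Consequently
\begin{equation}\label{eq:orth}
\langle\psi U,U^\sharp\rangle=\langle\psi U^\sharp,U^\sharp\rangle+o(1),
\qquad(\psi U)^\sharp=\psi U^\sharp+o(1).
\end{equation}
We now insert three test sequences in \eqref{eq:form}, each time using
\eqref{eq:homotopy}, \eqref{eq:orth} and $\ep/h\to0$.

First take $u'=(0,T_\ep(\bar\rho b/\bar a))$. Since $\dv b=0$ on $\RR^2$, the
field $\bar\rho b/\bar a$ is bounded in $H_0(\dv)$. Thus $\alpha',e'\to0$ and
$b'^\dagger=\rho\,\overline{b^\sharp}+o(1)$. We get $\int\cM(b^\sharp)\to0$,
so $b^\sharp\to0$.

Next take $u'=(T_\ep\varpi,0)$, with $\varpi$ regarded as a $3$-form. Then
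$w',e'\to0$, $\beta'=0$ and $d'=\varpi^\sharp+o(1)$. The terms containing $b$
tend to zero by the first step, and we get $\varpi^\sharp\to0$.

Finally take $u'=(1-S_\ep)u$. Then $U'=U^\sharp+o(1)$, the error in $e'$
being $O(\ep/h)$. The terms containing $b$ or $\varpi$ tend to zero, which
leaves
\[
\int\big(\lambda^2\cM(w^\sharp)+\lambda\cE(e^\sharp)\big)\,dy\to0.
\]
By \eqref{eq:two}, $w^\sharp,e^\sharp\to0$. The definitions of $e$ and
$\varpi$, and then \eqref{eq:b}, give
$\alpha^\sharp,d^\sharp,\beta^\sharp\to0$. So $U^\sharp\to0$.
\end{proof}

This already settles case (a). Indeed, for fixed $h$ the lemma shows that
$U_j$, which is supported in $\DD$, is precompact in $L^2$, and it tends
weakly to zero. For case (b) we also need to know that different flux
surfaces decouple.

\begin{lemma}\label{lem:normal}
If $\eta_j\to0$ and $\|u_j\|_{\eta_j}$ is bounded, then $y\cdot w_j$ and
$y\times\alpha_j$ are precompact in $L^2$.
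\end{lemma}

\begin{proof}
We have $\nabla\alpha_\phi=in\alpha+\Phi\times\beta$, so $\alpha_\phi$ is
bounded in $H^1$. Since $\Theta\times\Phi=y$,
\[
y\cdot w=\alpha_\phi-he_\phi,\qquad
y\times\alpha=-(y\cdot w)\Theta+h\,y\times e.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key} in case {\rm(b)}]
We begin by localizing to one flux surface. Let $\chi$ be a smooth real
radial function on $\DD$, so that $\nabla\chi$ is a bounded multiple of $y$.
The difference
$\langle P^z_\eta\chi u,u'\rangle-\langle P^z_\eta u,\chi u'\rangle$ consists
of terms of two kinds. Those of the first kind contain $\nabla\chi\cdot w$ or
$\nabla\chi\times\alpha$, which tend to zero by Lemma~\ref{lem:normal}. Those
of the second kind pair the precompact sequences $\nabla\chi\cdot w'$,
$\nabla\chi\times\alpha'$ with the weakly null sequences $w,\alpha,\beta,d$.
Hence $\chi u_j$ again satisfies \eqref{eq:singular}.

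Suppose the proposition fails. By a partition of unity, there are cutoffs
$\chi$ supported in arbitrarily short $r$-intervals with
$\limsup\|\chi u_j\|_{\eta_j}>0$. Normalizing and passing to a diagonal
sequence, we obtain a sequence satisfying \eqref{eq:singular}, with
$\eta_j\to0$ and $\|u_j\|_{\eta_j}=1$, whose supports shrink to $\{r=r_0\}$
for some $r_0\in[0,1]$. We may assume that the $\eta_j$ are all positive or
all zero. In the latter case, read $h=t=0$, $e=e'=0$ and $R/h=\infty$ below;
Lemma~\ref{lem:tight} is then not needed.

It is enough to prove that $w\to0$ in $L^2$. For then $\alpha\to0$, and the
test sequence $u'=u$ gives $\int(\cW(\beta,d)+\lambda\cE(e))\to0$. By
\eqref{eq:two} this contradicts $\|u\|_\eta=1$.

Let $\Pi_m$ be the orthogonal projection onto the poloidal harmonic
$\cL=im$. By \eqref{eq:beta}, $\cL1_{\{h|D|\leq R\}}w$ is bounded in $L^2$
for each $R$. Together with Lemma~\ref{lem:tight}, this reduces the problem
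to showing that
\begin{equation}\label{eq:goal}
\Pi_mw\to0\qquad\text{for each }m.
\end{equation}
Because the supports shrink, we may freeze the coefficients in
\eqref{eq:form} at $r=r_0$, with an error $o(1)$. By Lemma~\ref{lem:normal}
and \eqref{eq:b}, \eqref{eq:beta}, we have, with frozen coefficients and
errors in $L^2$,
\begin{equation}\label{eq:frozen}
b=(a\cL+inc)w-d\,B+ah\curl e+o(1),\qquad\varpi=V^{-1}\gamma p\,d+o(1).
\end{equation}

Fix $R$. We shall transform $b,w,d,e$ into functions
$\hat b,\hat w,\hat d,\hat e$ of $\theta$ and of a radial wave number $k$.
Here $k$ lies in a set $\cK_j$ on which $t=hk\leq R$, the transforms are
bounded in $L^2$, and $\hat b,\hat w$ are tangential. Write $\approx$ for
equality up to a term each of whose Fourier coefficients in $\theta$ tends to
zero in $L^2(\cK_j)$. For sequences bounded in $L^2$, this relation is
preserved under multiplication by smooth functions of $(t,\theta)$. We claim
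that
\begin{equation}\label{eq:constraint}
\hat b\approx X\hat w-\hat d\,B+at\,\nu\times\hat e,
\end{equation}
and that
\begin{equation}\label{eq:limit}
\begin{split}
\int_{\cK_j}\int_0^{2\pi}\Big[&\,G\hat b\cdot\big((a\pa_\theta-inc)
\overline{\hat w'}-\overline{\hat d'}B+at\,\nu\times\overline{\hat e'}\big)
+\gamma p\,\hat d\,\overline{\hat d'}\\
&+\lambda^2\rho\,G\hat w\cdot\overline{\hat w'}
+\lambda a^2V^2g^{-1}\hat e\cdot\overline{\hat e'}\Big]\longrightarrow0
\end{split}
\end{equation}
whenever $\hat w',\hat d',\hat e'$ are bounded in $L^2$ and proportional to
one fixed harmonic $e^{im\theta}$, with $\hat w'$ tangential. The transform
depends on whether $r_0$ is the axis.

\medskip
{\em Interior surfaces and the wall: $0<r_0\leq1$.} Let $I=[r_0/2,1]$, and
let $\mathsf c_k$, $\mathsf s_k$ be $\cos k(r-r_0/2)$, $\sin k(r-r_0/2)$,
normalized in $L^2(I)$. Let $\cK_j$ be the set of positive multiples $k$ of
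$\pi/|I|$ with $k\leq R/h$, with counting measure. Define
$\hat b,\hat w,\hat d$ as the cosine coefficients of the tangential parts of
$b$, $w$ and of $d$. Define $\hat e$ as the sine coefficients of all three
polar components of $e$.

By Lemma~\ref{lem:normal}, $w_r\to0$. On each harmonic,
$h\curl e=\nu\times h\pa_re+O(h)$. The $r$ component of \eqref{eq:frozen}
therefore gives $\Pi_mb_r\to0$. Since \eqref{eq:beta} holds for the extension
by zero, $\Pi_me_\theta$ and $\Pi_me_\phi$ lie in $H^1_0(I)$, also when
$r_0=1$. So we may integrate the tangential part of \eqref{eq:frozen} by
parts against $\mathsf c_k$ without boundary terms. This gives
\eqref{eq:constraint}.

For \eqref{eq:limit}, let $w'$ have tangential part $\sum\hat w'\mathsf c_k$,
and put
\[
w_r'=\sum k^{-1}\big(\hat d'-r^{-1}\pa_\theta\hat w'_\theta-in\hat w'_\phi\big)
\mathsf s_k,\qquad e'=\sum\hat e'\mathsf s_k,\qquad
\alpha'=w'\times\Theta+he',
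\]
all extended by zero outside $I$. Then $w_r'$ is bounded in $H_0^1(I)$, and
$d'$ equals $\sum\hat d'\mathsf c_k$ plus a precompact sequence. By
\eqref{eq:beta} and $hk\leq R$, $u'$ is a test sequence. By
Lemma~\ref{lem:normal}, $b'^\dagger$ is, up to a precompact sequence, the
cosine series with the coefficients that multiply $G\hat b$ in
\eqref{eq:limit}. The precompact terms are paired with weakly null ones and
disappear. The terms containing $b_r$ disappear too, since each harmonic of
$b_r$ tends to zero and the test sequence has a single harmonic. What is left
of $(J\times b)\cdot\bar w'$ is a triple product of tangential vectors, which
vanishes. Parseval's identity now gives \eqref{eq:limit}.

\medskip
{\em The axis: $r_0=0$.} The frozen coefficients are now constant in
Cartesian components, and $B$ and $J$ are multiples of $\Phi$. Let
$\mathcal F$ be the unitary Fourier transform in $y$, and write the dual
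variable as $k\nu$, $\nu=(\cos\theta,\sin\theta,0)$. We use the polar frame
in the {\em dual} plane. In this frame the frozen coefficients are precisely
the values at $r=0$ of their polar components. Also $\mathcal F$ commutes
with rotations, so $\cL$ again becomes $\pa_\theta$. Let $\cK_j=[1,R/h]$,
with measure $k\,dk$. Let $\hat b,\hat w$ be the tangential parts of
$\mathcal Fb,\mathcal Fw$, and put $\hat d=\mathcal Fd$,
$\hat e=i\mathcal Fe$. Then \eqref{eq:constraint} is the tangential part of
the transform of \eqref{eq:frozen}.

Since $w$ and $b$ are weakly null with bounded support, their transforms tend
to zero locally uniformly. Their divergences are bounded, so
$k\,\nu\cdot\mathcal Fw$ and $k\,\nu\cdot\mathcal Fb$ are bounded in $L^2$.
It follows that $\nu\cdot\mathcal Fw$ and $\nu\cdot\mathcal Fb$ tend to zero
in $L^2$. Define
\[
\mathcal Fw'=\hat w'-ik^{-1}(\hat d'-in\hat w'_\phi)\nu,\qquad
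\mathcal Fe'=-i\hat e',\qquad\alpha'=w'\times\Theta+he',
\]
with the transforms zero for $k\notin\cK_j$. Then $\mathcal Fd'=\hat d'$, and
the second summand of $w'$ is bounded in $H^1$, hence locally precompact.
Multiply $(w',\alpha')$ by a fixed radial cutoff, supported in the open disc
and equal to $1$ near $0$. By \eqref{eq:beta} the result is a test sequence,
and the cutoff does not affect its pairing with $u_j$ for large $j$. The term
containing $J$ disappears as before, and Plancherel's theorem gives
\eqref{eq:limit}.

\medskip
The rest of the argument is common to both cases. Put $v=\lambda\hat w$ and
$\mu=G\hat b$. Varying $\hat w'$, $\hat d'$ and $\hat e'$ separately in
\eqref{eq:limit}, we obtain
\[
\lambda\rho Gv\approx X\mu,\qquad\gamma p\,\hat d\approx B\cdot\mu,\qquad
\lambda aV^2g^{-1}\hat e\approx-t\,(g\hat b)\times\nu .
\]
For symmetric $g$ one has $g(x\times x')=(\det g)\,g^{-1}x\times g^{-1}x'$.
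Since $\det g=V^2$ and $\nu\cdot\hat b=0$, the last relation gives
\[
at\,\nu\times\hat e\approx-\lambda^{-1}t^2\,\nu\times(\hat b\times g^{-1}\nu)
=-\lambda^{-1}t^2g^{rr}\hat b .
\]
Substituting in \eqref{eq:constraint}, we find
\[
\lambda\rho Gv-X\mu\approx0,\qquad
(\lambda N+t^2g^{rr}G^{-1})\mu-Xv\approx0 .
\]
This is the system \eqref{eq:model} with scaled coefficients. Let
$Z_0=\diag(z/r,1)$, evaluated at $r_0$, and $Y=(Z_0v,Z_0^{-1}\mu)$. In terms
of the unscaled coefficients the system reads
\[
\cP(z(r_0),t^2z'(r_0)^{-2},\lambda)Y\approx0 .
\]
The left side is bounded in $L^2(\cK_j;H^{-1})$, so it tends to zero in
$L^2(\cK_j;H^{-2})$. Because $\lambda\notin\Sigma$, the operator is
invertible from $H^{-1}$ to $H^{-2}$, uniformly for $t$ in the compact
interval $[0,R]$. Hence $Y\to0$ in $L^2(\cK_j;H^{-1})$, and in particular
$\hat w\approx0$.

It remains to account for the rest of $\Pi_mw$. Its radial part was shown to
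tend to zero. The wave numbers below $\cK_j$ contribute $o(1)$ by weak
convergence. Those above $\cK_j$ contribute an amount whose upper limit tends
to zero as $R\to\infty$. At the axis this is Lemma~\ref{lem:tight}. For
$r_0>0$ it follows from that lemma as well, because the cosine coefficients
of $1_{\{h|D|\leq\sqrt R\}}w$ with $k>R/h$ have norm $O(R^{-1/2})$. This
proves \eqref{eq:goal}.
\end{proof}

With Proposition~\ref{prop:key} established, the proofs of
Theorems~\ref{thm:paradox} and~\ref{thm:quasi} are finished.

\section{Further directions}
Our results say nothing at the thresholds. The one-dimensional theory
suggests that curves of resistive eigenvalues issue from them, and the system
\eqref{eq:model} is the natural starting point for describing these curves in
a torus. The threshold $0$, which carries the tearing and resistive
interchange modes, is of a different nature, since the forms \eqref{eq:two}
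degenerate there. We have also not obtained a rate of convergence, and our
constants depend on $n$.

It would be of interest to allow a vacuum region or an equilibrium flow.
Stellarators appear to need a new idea. Without axial symmetry the derivative
along $B$ is no longer elliptic on the flux surfaces, and we see no reason for
the thresholds to remain discrete.

\end{document}
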